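\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
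\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arccot}{\operatorname{arccot}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hs}{\mathfrak{I}_2}
\newcommand{\tc}{\mathfrak{I}_1}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Super-critical well-posedness for INLS]{Super-critical well-posedness for the
intermediate nonlinear Schr\"odinger equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the global flow of the defocusing intermediate nonlinear Schr\"odinger equation
(INLS) for large data that are rougher than the scaling-critical space $L^2(\R)$. We measure
the negative frequencies of the data in $H^r$ and the positive frequencies in $H^s$, and prove
that the data-to-solution map extends continuously, with values in $L^2_{\loc}(\R^2)$, if and
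only if either $r>0$ and $s\geq-\frac12$, or $r=0$ and $s\geq0$. All these data lie in one
phase space on which the flow is a continuous group. For $s>-\frac14$ the solutions are also
continuous curves in a Sobolev space. The proof rests on an explicit formula at finite depth
and on trace class scattering theory for a second Lax operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the intermediate nonlinear Schr\"odinger equation (INLS):
\begin{equation}\label{INLS}
\left\{
\begin{aligned}
&\dt u+i\dx^2u=\beta u(1+i\mathcal T_h)\dx(|u|^2),\\
&u|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
Here $u:\R\times\R\to\C$, $\beta\in\R$, $0<h<\infty$, and $\mathcal T_h$ is the Fourier
multiplier with symbol $-i\coth(h\xi)$. Pelinovsky \cite{Pel1} obtained \eqref{INLS} as an
envelope equation for internal waves, and Pelinovsky--Grimshaw \cite{Pel3} showed that it is
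completely integrable. It is defocusing when $\beta>0$. The rescaling
\begin{equation}\label{scale}
u(t,x)\mapsto\ld^{-\frac12}u(\ld^{-2}t,\ld^{-1}x)
\end{equation}
replaces $h$ by $\ld h$ and preserves the mass $\|u\|_{L^2}^2$, so $L^2(\R)$ is the critical
space.

Local well-posedness in $H^s(\R)$ was proved by de Moura \cite{dM} for small data and
$s\geq1$, by de Moura--Pilod \cite{dMP} for $s>\frac12$, and by Chapouto--Forlano--Laurens
for $s>\frac14$ in \cite{CFL1} and for all $s>0$ in \cite{CFL}. These results allow an extra
term $i\gamma|u|^2u$. For \eqref{INLS} and $0<s<\frac12$, the solutions of \cite{CFL} are
global if the mass is small, or conditionally on an equicontinuity property. Hadama \cite{Had}
reached $L^2(\R)$ for small data. For $s<0$ the solution map cannot be $C^3$ at the origin
\cite{PdM}. The limit $h=\infty$ is the continuum Calogero--Moser equation (CCM). It preserves
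the Hardy space $L^2_+(\R)$, where Killip--Laurens--Vi\c{s}an \cite{KLV} proved critical
well-posedness, following G\'erard--Lenzmann \cite{GL}. All of these well-posedness results
require finite mass.

Our aim is to go below $L^2(\R)$. The symbol $1+\coth(h\xi)$ of $1+i\mathcal T_h$ decays
exponentially as $\xi\to-\infty$, so the two frequency half-lines play different roles. We
measure them separately. With $\PP_\pm$ the projections onto $\{\pm\xi>0\}$, define
$H^{r,s}$ by
\[
\|u\|_{H^{r,s}}^2=\|\PP_-u\|_{H^r}^2+\|\PP_+u\|_{H^s}^2 ,
\]
so that $H^{s,s}=H^s(\R)$. The relevant range of exponents is
\begin{equation}\label{range}
r>0\ \text{ and }\ s\geq-\tfrac12,\qquad\text{or}\qquad r=0\ \text{ and }\ s\geq0 .
\end{equation}
For $\beta>0$, data in $H^\infty(\R)$ have global smooth solutions. As in \cite{KT,KV}, rough
solutions are understood as limits of these. Spaces of continuous functions of $t\in\R$ carry
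the topology of locally uniform convergence.

\begin{theorem}\label{THM:GWP}
Let $\beta>0$ and $0<h<\infty$, and assume \eqref{range}. For every $u_0\in H^{r,s}$ there is
a unique $u\in L^2_{\loc}(\R^2)$ such that, whenever $u_{0,n}\in H^\infty$ and $u_{0,n}\to u_0$
in $H^{r,s}$, the corresponding solutions of \eqref{INLS} converge to $u$ in
$L^2_{\loc}(\R^2)$. Moreover:

\noindent\textup{(i)} There is a complete metric space $\X$, independent of $(r,s)$ and
containing $H^\infty$ densely, such that the flow extends to a jointly continuous group
$\R\times\X\to\X$. The inclusion of $H^\infty$ extends to a continuous injection
$H^{r,s}\to\X$, and the map $u_0\mapsto u$ extends continuously from $\X$ to
$L^2_{\loc}(\R^2)$.

\noindent\textup{(ii)} If $r=s=0$, the map $u_0\mapsto u$ is continuous from $L^2$ to
$C(\R;L^2)$.

\noindent\textup{(iii)} If $r>0$ and $-\frac14<s<0$, the map $u_0\mapsto u$ is continuous from
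$H^{r,s}$ to $C(\R;H^{\rho,\sigma})$, and $\sup_{t\in\R}\|u(t)\|_{H^{\rho,\sigma}}<\infty$,
whenever
\[
\sigma<\frac{s}{1+2s}\qquad\text{and}\qquad
\rho<\min\Big(r,\frac12+s\Big)+\frac{s}{1+2s}.
\]
\end{theorem}

Thus, for the defocusing equation, the hypothesis of positive regularity in
\cite[Theorem 1.1]{CFL} is needed on the negative frequencies only. The positive frequencies
may lie half a derivative below scaling, there is no size restriction, and the solutions are
global. The space $\X$ is defined in Section~\ref{SEC:flow} through the Lax operators. By
(iii), for $0<r\leq\frac12$ the equation is also globally well-posed in the linear space
$\bigcap_{\eps>0}H^{r-\eps,-\eps}$, which contains data of infinite mass.

The range \eqref{range} cannot be enlarged.

\begin{theorem}\label{THM:ill}
Let $\beta>0$, $0<h<\infty$ and $T>0$, and suppose that $(r,s)\in\R^2$ does not satisfy
\eqref{range}. There are $u_{0,n},u_0\in H^\infty$ with $u_{0,n}\to u_0$ in $H^{r,s}$ such
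that the solutions $u_n$ do not converge to $u$ in $L^2_{\loc}((-T,T)\times\R)$. If $r<0$, or
if $r=0$ and $s<0$, the convergence fails even in the sense of distributions.
\end{theorem}

Note the jump at $r=0$. Any positive regularity on the negative frequencies permits
$s=-\frac12$, while $r=0$ permits no negative $s$ at all.

\subsection{Overview of the proofs}

We use the Lax operator $L$ of \cite{CFL1}, whose kernel involves $\coth$, together with a
second Lax operator $A$, whose kernel involves $1/\sinh$. For $\beta>0$, the latter is a
nonnegative perturbation of $D=-i\dx$. When $\beta=1$ and $h=\frac\pi2$, the unitary
propagators $U$ and $V$ of the two Lax pairs satisfy $u(t)=U(t)u_0$ and
\begin{equation}\label{formal}
e^{\pm2tA_{u_0}}e^{\mp x}=e^{it}\,V(t)^*e^{\mp x}U(t).
\end{equation}
This is a continuum version of the Olshanetsky--Perelomov solution of the hyperbolic
Calogero--Moser system \cite{OP}. The idea of identifying limits of smooth solutions by an
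explicit formula comes from \cite{KLV}, which builds on \cite{Ger}. Here the formula
determines $U(t)$ and $V(t)$ only up to a multiplication operator (Lemma~\ref{LEM:rigid}).

To remove this ambiguity, we show that $V(t)$ is close to the free propagator at large negative
frequencies. The error is controlled by a conserved quantity $\Theta$, a Poisson integral of
the spectral shift function of the pair $(A,D)$; related trace formulas for CCM appear in
\cite{KLV,FR}. The quadratic part of $\Theta$ is comparable to $\|u\|_{H^{0,-1/2}}^2$, which
explains the exponents in \eqref{range}. When $r>0$, a Galilean boost makes any datum small in
$H^{r,-1/2}$, and then $\Theta$ is small. We never propagate the smallness of the norm. At
later times we use only the conserved quantities, through an operator inequality
(Lemma~\ref{LEM:comp}) and a local smoothing estimate (Lemma~\ref{LEM:LS}).

Theorem~\ref{THM:ill} comes from the following mechanism. A concentrated bump of negative
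frequency acts on the rest of the solution as a jump in the phase. A jump in the phase, in
turn, moves mass from positive to negative frequencies. Repeating this on many scales amplifies
an arbitrarily small jump to a change of sign.

\begin{remark}\label{RMK:foc}
The assumption $\beta>0$ is necessary when $s<0$. For $\beta<0$ and $0<k<\pi/h$, equation
\eqref{INLS} has the bright soliton (cf.\ \cite{Tut})
\[
u(t,x)=\Big(\frac{k\sin kh}{2|\beta|}\Big)^{\frac12}e^{-ik^2t/4}\sech\frac{k(x-ih)}2 .
\]
As $k\uparrow\pi/h$ we have $|\ft u|\sim(\sin kh)^{1/2}e^{h\xi}\sech(\pi\xi/k)$. Hence
$u(0)\to0$ in $H^{r,s}$ for all $r\in\R$ and $s<0$, whereas
$|u(t)|^2\to\frac{2\pi}{|\beta|}\delta_0$ for all $t$.
\end{remark}

\begin{remark}
Unlike the local theory of \cite{CFL}, our argument uses integrability and does not allow the
term $i\gamma|u|^2u$. We do not treat $h=\infty$. For $s<0$ we do not claim that $H^{r,s}$
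itself is invariant or that a Duhamel formula holds. For $-\frac12\leq s\leq-\frac14$,
continuity in time and the initial condition are understood in $\X$.
\end{remark}

\section{Preliminaries}

\subsection{Notation}
By \eqref{scale} and $u\mapsto\sqrt\beta\,u$, we assume from now on that $\beta=1$ and
$h=\frac\pi2$. The Fourier transform is unitary, the inner product is antilinear in the first
slot, and $\kb fg$ is the operator $f\jb{g,\cdot}$. We write $\|\cdot\|$ for the norm of $L^2$
and for the operator norm on it, and $\tc$, $\hs$ for the trace and Hilbert--Schmidt classes.
For an operator $R$ we put $\Re R=\frac12(R+R^*)$ and $\Im R=\frac1{2i}(R-R^*)$. Functions act
by multiplication. We also set $L^2_{T,x}=L^2([-T,T]\times\R)$ and
\[
R_D(z)=(D-z)^{-1},\quad S(t)=e^{itD^2},\quad\chi_y(x)=\sech(x-y),\quad\tau_y(x)=\tanh(x-y).
\]
Self-adjoint operators are said to converge if they converge in the strong resolvent sense to
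a self-adjoint operator. By the Trotter--Kato theorem \cite[Theorem VIII.22]{RS}, this holds if
their resolvents converge strongly at two conjugate non-real points and the limits are
injective. (The two limits are adjoint to each other, so they then have dense range.)

\subsection{Two Lax pairs}
Let $\Pi=\frac12(1+i\mathcal T_h)$ and $F$ be the Fourier multipliers with symbols
$\Pi(\xi)=(1-e^{-\pi\xi})^{-1}$ and $F(\xi)=(1+e^{-\pi\xi})^{-1}$. Their convolution kernels are
\[
\tfrac12\delta+\tfrac i{2\pi}\,\mathrm{p.v.}\coth x\qquad\text{and}\qquad
\tfrac12\delta+\tfrac i{2\pi}\,\mathrm{p.v.}\tfrac1{\sinh x}.
\]
For $u\in H^\infty$, define the self-adjoint operators
\[
L_u=D+u\Pi\cj u,\quad H_u=D^2+2uD\Pi\cj u,\qquad
A_u=D+uF\cj u,\quad\wt H_u=D^2+2uDF\cj u,
\]
the first-order ones on $H^1$ and the second-order ones on $H^2$. We often omit the subscript
$u$. Note that
\begin{equation}\label{J}
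L_u=A_u+J_u,\quad\text{where $J_u$ has the kernel }\
\tfrac i{2\pi}u(x)\tanh\big(\tfrac{x-x'}2\big)\cj u(x').
\end{equation}
Given a smooth solution $u$, let $U(t)$ and $V(t)$ be the unitary propagators defined by
$\dt U=iH_{u(t)}U$, $\dt V=i\wt H_{u(t)}V$ and $U(0)=V(0)=1$. They exist and preserve $H^2$ by
\cite[Theorem X.70]{RS}.

\begin{lemma}\label{LEM:Lax}
We have $u(t)=U(t)u_0$, $L_{u(t)}=U(t)L_{u_0}U(t)^*$ and $A_{u(t)}=V(t)A_{u_0}V(t)^*$.
\end{lemma}

\begin{proof}
Equation \eqref{INLS} reads $\dt u=iH_uu$, and $\dt L=i[H,L]$ is \cite[Proposition 6.1]{CFL1}.
With $\varrho=|u|^2$ and $W=2D\Pi\varrho$, expanding the commutator gives
\[
-i\dt A-[\wt H,A]=u\big\{WF-F\cj W-2F(D\varrho)F\big\}\cj u .
\]
The braces vanish because $\Pi(\eta)F(\xi)+\Pi(-\eta)F(\xi+\eta)=F(\xi)F(\xi+\eta)$.
\end{proof}

In particular, the mass is conserved, and so is
\[
\|L_uu\|^2=\|(D+\tfrac12\varrho)u\|^2+\tfrac14\|u\mathcal T_h\varrho\|^2
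+\tfrac12\jb{\varrho,\dx\mathcal T_h\varrho}.
\]
All three terms are nonnegative. Hence $\|\dx|u|\|\leq\|L_uu\|$ and
\begin{equation}\label{H1}
\|Du\|\leq(1+\|u\|^2)\|L_uu\| .
\end{equation}
Smooth solutions persist while their $H^1$-norm is bounded (see \cite{dMP} and
\cite[Section 5.1]{CFL}). This recovers the known fact that they are global.

\section{Conservation laws and the explicit formula}

In this section and the next, $u\in H^\infty$ or $u$ is a smooth solution.

\subsection{A conserved measure}
For $|\Im k|<1$, put
\[
A_k=D+uF(D-k)\cj u,\qquad
\Gamma_k=-\partial_kA_k=\frac1{2\pi}\int F'(\eta-k)\kb{e^{i\eta x}u}{e^{i\eta x}u}\,d\eta .
\]
The map $k\mapsto\Gamma_k\in\tc$ is analytic. The kernel of $A_k-A$ is
$\frac i{2\pi}u(x)\frac{e^{ik(x-x')}-1}{\sinh(x-x')}\cj u(x')$. Hence $A_k-A$ extends
continuously in $\hs$ to $|\Im k|\leq1$, and
\begin{equation}\label{Ai}
A_{\mp i}=L\pm\tfrac i{2\pi}\kb uu .
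\end{equation}
For real $k$ we have $A_k=e^{ikx}(A+k)e^{-ikx}$ and $\Gamma_k=e^{ikx}\Gamma_0e^{-ikx}\geq0$.
Comparing kernels shows that $\Gamma_0=\frac1{4\pi}\int\kb{\chi_yu}{\chi_yu}\,dy$. Define a
positive measure $\nu=\nu_u$, of total mass $\frac1{2\pi}\|u\|^2$, by
\begin{equation}\label{nu}
\int\omega\,d\nu=\tr\big(\Gamma_0\,\omega(A)\big)
=\frac1{4\pi}\int\jb{\chi_yu,\omega(A)\chi_yu}\,dy .
\end{equation}
For $\Im z>0$ and $\kk\geq1$, we set
\begin{align*}
\Theta(z)&=\int_0^\infty\tr\big(\Gamma_k\Im(A_k-z)^{-1}\big)\,dk
=\int\arccot\Big(\frac{\ld-\Re z}{\Im z}\Big)d\nu(\ld),\\
\E(\kk)&=\int\frac{d\nu(\ld)}{|\ld-i\kk|},
\end{align*}
where $\arccot$ takes values in $(0,\pi)$. The function $\Theta$ is nondecreasing in $\Re z$
and tends to zero as $\Re z\to-\infty$. Comparing integrands gives
\begin{equation}\label{elem}
\E(\kk)\les\Theta(i-\kk),\qquad\E(1)\leq\kk\E(\kk)\les\Theta(i\kk)\les\|u\|^2 .
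\end{equation}
Finally, let
\[
m(z)=(L-z)^{-1}u,\qquad\mu(z)=\frac1{2\pi}\jb{u,m(z)},\qquad
\I(z)=\frac12\int_{-1}^1\int\frac{d\nu(\ld)}{\ld+i\alpha-z}\,d\alpha ,
\]
the last for $|\Im z|>1$. The function $\I$ determines $\nu$ among all measures with
$\int\jb\ld^{-1}d\nu<\infty$. Indeed, if $\mathcal S(z)=\int\frac{d\nu}{\ld-z}$, then
$2i\I'(z)=\mathcal S(z+i)-\mathcal S(z-i)$, and $\mathcal S$ is recovered by telescoping.

\begin{lemma}\label{LEM:det}
For $|\Im z|>1$,
\begin{equation}\label{det}
1+i\mu(z)=e^{2i\I(z)}\big(1-i\mu(z)\big).
\end{equation}
Consequently $\nu$, $\Theta$ and $\E$ are conserved. If $\kk\geq2$ and $\E(\kk)\leq\frac14$, then
\begin{equation}\label{mubd}
|\mu(i\kk)|+\kk\|m(i\kk)\|^2\les\E(\kk).
\end{equation}
\end{lemma}

\begin{proof}
By analyticity we may take $|\Im z|$ large. The identity
$\tr(\Gamma_k(A_k-z)^{-1})=\int\frac{d\nu}{\ld+k-z}$ holds for real $k$, hence for $|k|<1$.
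Thus, for $0<a<1$,
\[
\det\big[(A_{-ia}-z)(A_{ia}-z)^{-1}\big]
=\exp\Big(i\int_{-a}^a\int\frac{d\nu(\ld)}{\ld+i\alpha-z}\,d\alpha\Big).
\]
Now $A_{-ia}-A_{ia}=\frac i\pi\int p_a(\eta)\kb{e^{i\eta x}u}{e^{i\eta x}u}\,d\eta$, where
$p_a=\Im F(\cdot+ia)\geq0$ and $\int p_a(\eta)e^{i\eta x}d\eta=\frac{\sinh ax}{\sinh x}$. So
$p_a$ is an approximate identity as $a\uparrow1$, and $A_{-ia}-A_{ia}\to\frac i\pi\kb uu$ in
$\tc$. By \eqref{Ai}, the determinant tends to
$1+\frac i\pi\jb{u,(A_i-z)^{-1}u}=\frac{1+i\mu}{1-i\mu}$. This proves \eqref{det}.

By Lemma~\ref{LEM:Lax}, $\mu$ is conserved, hence so are $\I$ and $\nu$. For \eqref{mubd}, use
$|\I(i\kk)|\leq2\E(\kk)$, $\mu=\tan\I$ and $\kk\|m(i\kk)\|^2=2\pi\Im\mu(i\kk)$.
\end{proof}

\subsection{The explicit formula}
Let $G^\pm=A_{\mp i}\pm i$, which is formally $e^{\pm x}Ae^{\mp x}$. By \eqref{Ai},
$(G^+)^*=G^-$, and $e^{\pm i\theta G^\pm}$ is a contraction for $\theta\geq0$. The rank one
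resolvent formula and \eqref{det} give
\begin{equation}\label{rank1}
(A_{\mp i}-z)^{-1}=(L-z)^{-1}\mp\frac i{2\pi}\frac{\kb{m(z)}{m(\cj z)}}{1\pm i\mu(z)},
\qquad\frac1{1\pm i\mu}=\frac{1+e^{\mp2i\I}}2,
\end{equation}
for $|\Im z|>1$. Since $|\ld-i|\les|\ld-z|\,|z|/|\Im z|$ for $\ld\in\R$ and such $z$, we obtain
\begin{equation}\label{Gbd}
\|(G^\pm-z)^{-1}\|\leq Ce^{C|z|/|\Im z|}\qquad\text{for }|\Im z|\geq3,
\end{equation}
where $C$ depends only on upper bounds for $\E(1)$ and $\|m(i)\|$. By a \emph{Gaussian} we mean
a function $\varphi(z)=e^{-az^2+bz}$ with $a>0$ and $b\in\C$. By \eqref{Gbd}, we may define the
bounded operators
\begin{equation}\label{calc}
\varphi(G^\pm)=\frac1{2\pi i}\Big(\int_{\R-3i}-\int_{\R+3i}\Big)\varphi(z)(z-G^\pm)^{-1}dz .
\end{equation}
The precise form of \eqref{formal} is as follows.

\begin{proposition}\label{PROP:formula}
Let $A$ and $G^\pm$ be associated with $u_0$, let $\varphi$ be a Gaussian, and put
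$\varphi^\pm=\varphi(G^\pm)$, $U=U(t)$, $V=V(t)$. If $f\in L^2$ and $e^{\pm x}f\in L^2$, then
\begin{align}
e^{\pm x}\varphi(A)f&=\varphi^\pm e^{\pm x}f,\label{F0}\\
e^{\pm x}Ve^{\pm2tA}\varphi(A)f&=e^{it}\,U\varphi^\pm e^{\pm x}f,\label{F1}\\
e^{\pm x}e^{\mp2tA}\varphi(A)V^*f&=e^{-it}\varphi^\pm U^*e^{\pm x}f.\label{F2}
\end{align}
\end{proposition}

\begin{proof}
For real $k$ we have $(A_k-k-z)^{-1}e^{ikx}f=e^{ikx}(A-z)^{-1}f$. Pair this with a function in
$C_c^\infty$, continue analytically to $k=\mp i$ for $|\Im z|$ large, and then continue in $z$.
This gives $(G^\pm-z)^{-1}e^{\pm x}f=e^{\pm x}(A-z)^{-1}f$ for $|\Im z|\geq3$, and \eqref{F0}
follows.

Let $V_k(t)$ be the propagator of $D^2+2u(t)DF(D-k)\cj{u(t)}$. This operator is a bounded
perturbation of $\wt H$, analytic in $|\Im k|<1$. As $k\to\mp i$ along the imaginary axis, the
symbols $\xi(F(\xi-k)-F(\xi))$ are uniformly bounded and converge a.e.\ to
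$\xi(\Pi(\xi)-F(\xi))$. By the Dyson series, $V_k(t)$ is analytic in $k$ and tends strongly to
$U(t)$. For real $k$ the generator equals $e^{ikx}(\wt H_{u(t)}+2kA_{u(t)}+k^2)e^{-ikx}$, so
Lemma~\ref{LEM:Lax} gives
\[
V_k(t)e^{ikx}g=e^{ik^2t}e^{ikx}V(t)e^{2iktA}g .
\]
Take $g=\varphi(A)f$, which lies in the domains of $e^{\pm x}$ and $e^{\pm2tA}$. Continuing to
$k=\mp i$ as before yields \eqref{F1}. Finally, \eqref{F2} is \eqref{F1} for the evolution from
time $t$ to time $0$, since $G^\pm_{u(t)}=UG^\pm_{u_0}U^*$ by \eqref{Ai} and
Lemma~\ref{LEM:Lax}.
\end{proof}

\section{A-priori estimates}

The constants in this section depend on $u$ only through the stated bounds on $\Theta$ and
$\E$. The estimates therefore hold uniformly in time.

\subsection{Comparison with the free operator}
Although $A\geq D$, neither operator is semi-bounded, so the usual monotonicity of resolvents
is unavailable. The next lemma replaces it.

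\begin{lemma}\label{LEM:comp}
Let $\Im z=1$, $k\geq0$ and $R_k=(A_k-z)^{-1}$. Then $\|R_0-R_D(z)\|_{\tc}\leq\Theta(z)$. If
$\theta_0,\theta_1\in(-\frac\pi2,\frac\pi2)$ and $\theta_1-\theta_0\geq\Theta(z-k)$, then
\begin{equation}\label{comp}
\Re R_k+\tan\theta_0\,\Im R_k\leq\Re R_D(z)+\tan\theta_1\,\Im R_D(z).
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_\ell R_\ell=R_\ell\Gamma_\ell R_\ell$, and $R_\ell\to R_D(z)$ strongly as
$\ell\to\infty$. Let $e(\ell)=\tr(\Gamma_\ell\Im R_\ell)$, so that
$\int_k^\infty e=\Theta(z-k)$. Since $\Im R_\ell=R_\ell^*R_\ell=R_\ell R_\ell^*$, we have
$\|\partial_\ell R_\ell\|_{\tc}\leq e(\ell)$. This gives the first claim.

Fix $f\in L^2$ and put $\zeta(\ell)=\jb{f,R_\ell f}$, $p=\Gamma_\ell^{1/2}(\Re R_\ell)f$ and
$q=\Gamma_\ell^{1/2}(\Im R_\ell)f$. Then
\[
\zeta'=\|p\|^2-\|q\|^2+2i\Re\jb{p,q}\qquad\text{and}\qquad\|q\|^2\leq e\,\Im\zeta .
\]
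With $\theta(\ell)=\theta_0+\int_k^\ell e$, it follows that
\[
(\Re\zeta+\tan\theta\,\Im\zeta)'=\|p+q\tan\theta\|^2+(e\,\Im\zeta-\|q\|^2)\sec^2\theta\geq0 .
\]
Integrating over $\ell\geq k$ proves \eqref{comp}.
\end{proof}

\begin{lemma}\label{LEM:H18}
If $\Theta(i-N)\leq\frac\pi4$, then $\|f\|_{H^{1/8}}\les_N\|\jb A^{1/8}f\|$.
\end{lemma}

\begin{proof}
Apply \eqref{comp} with $k=0$, $\theta_0=0$, $\theta_1=\frac\pi4$ and $z=i-N-\ell$, and
integrate against $\ell^{-1/4}d\ell$ over $\ell>0$. For $\Im w=-1$ we have
$\int_0^\infty\frac{\ell^{-1/4}}{w+\ell}d\ell=cw^{-1/4}$ with $c>0$, and
$0<\arg w^{-1/4}<\frac\pi4$. Hence $|A+N-i|^{-1/4}\leq2|D+N-i|^{-1/4}$. Now take inverses.
\end{proof}

\begin{lemma}\label{LEM:Sob}
Let $-\frac14<s<0$ and $r_*>0$. Suppose that
\begin{equation}\label{decay}
\E(N)\les N^{-1-2s}\quad\text{and}\quad\Theta(i-N)\les N^{-2r_*}\qquad\text{for }N\geq1.
\end{equation}
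Let $-\frac12<\sigma<\frac s{1+2s}$ be such that $s':=(1+2s)\sigma>-\frac14$, and let
$\rho<r_*+\sigma$. Then
\begin{equation}\label{Sob}
\|f\|_{H^\sigma}\les\|\jb A^{s'}f\|\quad\text{for all }f\in L^2,
\qquad\text{and}\qquad\|u\|_{H^{\rho,\sigma}}\les1 .
\end{equation}
\end{lemma}

\begin{proof}
For $\eta\in C_c^\infty(\R;[0,1])$, the function
$\eta_N^\sharp(\xi)=\int\frac{\eta(\ld/N)}{\xi-\ld-i}d\ld$ satisfies
$|\eta_N^\sharp(\xi)|\les\omega_N(\xi):=\frac N{N+|\xi|}$. Suppose that
$\Theta(\ld+i-k)\leq\vartheta\leq\frac\pi8$ on the support of $\eta(\cdot/N)$. Apply
\eqref{comp} with $z=\ld+i$, $\theta_0=\vartheta-\frac\pi2$ and $\theta_1=2\vartheta-\frac\pi2$,
and integrate against $\eta(\ld/N)$. We obtain
\begin{equation}\label{comp2}
\Im\eta_N^\sharp(D)\les\vartheta\,\omega_N(D)+\vartheta\,\omega_N(A_k)+\Im\eta_N^\sharp(A_k).
\end{equation}
First take $k=N$, and $\eta$ supported in $[-\frac12,\frac12]$ and equal to $1$ on
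$[-\frac14,\frac14]$. For each small $\vartheta$ there is $N_0$ such that
\begin{equation}\label{comp3}
\ind_{|D|\leq N/4}\les\vartheta\,\omega_N(D)+\omega_N(A_N)\qquad\text{for }N\geq N_0 .
\end{equation}

To pass from $A_N$ to $A$, let $\Lambda=N^{1/(1+2s)}\geq N$ and
\[
E_k=\int_\Lambda^\infty y^{-\frac12}\Im(A_k-iy)^{-1}dy\sim(\Lambda+|A_k|)^{-\frac12}.
\]
For $0\leq k\leq N$ and $y\geq\Lambda$,
\[
|\partial_k\jb{f,(A_k-iy)^{-1}f}|\leq\tr\big(\Gamma_k|A_k-iy|^{-1}\big)\jb{f,|A_k-iy|^{-1}f},
\]
and the trace is at most $2\E(\Lambda)\les N^{-1}$. Thus
$|\partial_k\jb{f,E_kf}|\les N^{-1}\jb{f,E_kf}$, and Gronwall's inequality gives
$\omega_N(A_N)\les\Lambda^{1/2}E_N\les\Lambda^{1/2}(\Lambda+|A|)^{-1/2}$. Multiply
\eqref{comp3} by $N^{2\sigma}=\Lambda^{2s'}$ and sum over dyadic $N\geq N_0$:
\[
(N_0+|D|)^{2\sigma}\leq C_\sigma\vartheta\,(N_0+|D|)^{2\sigma}+C\jb A^{2s'} .
\]
Choosing $\vartheta$ small proves the first estimate in \eqref{Sob}.

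Next, $\tr(\Gamma_0\,\omega(D))=\frac1{2\pi}\int(\omega*F')|\ft u|^2d\xi$. Since
$\nu([-N,N])\les N^{-2s}$ and $s'<s$, we get
\[
\|u\|_{H^\sigma}^2\les\tr(\Gamma_0\jb D^{2\sigma})\les\int\jb\ld^{2s'}d\nu\les1 .
\]
Finally, use \eqref{comp2} for large $N$ with $k=0$, $\vartheta=CN^{-2r_*}$, and $\eta$
supported in $[-3,-\frac12]$ and equal to $1$ on $[-2,-1]$. Taking the trace against $\Gamma_0$
gives
\[
\int_{-2N}^{-N}|\ft u|^2d\xi\les N^{-2r_*}\big(N^{-2\sigma}+N\E(N)\big)+\Theta(i-\tfrac N2)
\les N^{-2(r_*+\sigma)} .\qedhere
\]
\end{proof}

\subsection{Large negative frequencies}
We adapt the Rosenblum--Kato estimate for wave operators \cite[Chapter X]{Kato}.

\begin{lemma}\label{LEM:wave}
For $\Im z=1$, $t\in\R$ and Schwartz $f$,
\[
\|V(t)^*f-S(-t)f\|^2\les\Theta(z)\,\|(\xi-z)\ft f\|_{L^\infty}^2 .
\]
\end{lemma}

\begin{proof}
The Cayley transforms $C=1+2i(A-z)^{-1}$ and $C_0=1+2iR_D(z)$ are unitary, $C_0$ has absolutely
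continuous spectrum, and $\|C-C_0\|_{\tc}\leq2\Theta(z)$ by Lemma~\ref{LEM:comp}. The
Birman--Krein theorem \cite{BK}, \cite[Chapter 6]{Yaf} states that, for such a pair, the strong
limit $\Omega=\lim_{j\to\infty}C^{-j}C_0^j$ exists. It is an isometry and $C\Omega=\Omega C_0$.
Telescoping gives
\[
\|(\Omega-1)f\|^2=2\Re\jb{\Omega f,(\Omega-1)f}
=2\Re\sum_{j\geq0}\jb{C_0^{j+1}f,\Omega^*(C_0-C)C_0^jf}.
\]
By Parseval's identity on the circle,
$\sum_j|\jb{g,C_0^jf}|^2\leq\pi\|(\xi-z)\ft f\|_{L^\infty}^2\|g\|^2$ for all $g\in L^2$. The
singular value decomposition of $\Omega^*(C_0-C)$ then yields
\begin{equation}\label{Kato}
\|(\Omega-1)f\|^2\leq4\pi\Theta(z)\|(\xi-z)\ft f\|_{L^\infty}^2 .
\end{equation}
As $j\to\infty$, $C_0^jf\rightharpoonup0$ in $H^2$, and $\wt H-D^2$ is compact from $H^2$ to
$L^2$. By Duhamel's formula, $(V(t)-S(t))C_0^jf\to0$. Lemma~\ref{LEM:Lax} now gives
$V(t)\Omega_{u_0}=\Omega_{u(t)}S(t)$. The claim follows from \eqref{Kato} at times $0$ and $t$.
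\end{proof}

\subsection{Local smoothing}
The next lemma recovers $u$ from $m$.

\begin{lemma}\label{LEM:LS}
Let $\kk\geq2$ and $\E(\kk)\leq\frac14$. Put $m=m_{u(t)}(i\kk)$ and
$q_y=\frac1{2\pi}\jb{u,\tau_ym}$. Then
\begin{equation}\label{chim}
(A-i\kk)\chi_ym=(1+iq_y)\chi_yu+i\chi_y\tau_ym\qquad\text{and}\qquad|q_y|\les\E(\kk).
\end{equation}
Moreover, if $u_n$ are smooth solutions with $\lim_{\kk\to\infty}\sup_n\E_{u_n}(\kk)=0$, then
for every $T>0$,
\begin{equation}\label{LS}
\lim_{\kk\to\infty}\sup_n\big\|\chi_0\big(u_n+i\kk\,m_{u_n}(i\kk)\big)\big\|_{L^2_{T,x}}=0 .
\end{equation}
\end{lemma}

\begin{proof}
We omit the subscript $y$. The elementary identities
\[
\frac{\chi(x')}{\sinh(x-x')}-\chi(x)\coth(x-x')=\chi(x)\tau(x'),\qquad
\frac{\tau(x)-\tau(x')}{\sinh(x-x')}=\chi(x)\chi(x')
\]
show, on comparing kernels, that
\begin{equation}\label{virial}
A\chi-\chi L=i\chi\tau+\tfrac i{2\pi}\kb{\chi u}{\tau u}\qquad\text{and}\qquad
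i[H,\tau]=2\chi A\chi .
\end{equation}
Applying the first of these to $m$ gives the identity in \eqref{chim}. With $R=(A-i\kk)^{-1}$,
it follows that
\[
-2\pi\,\partial_yq=\jb{\chi u,\chi m}=(1+iq)\jb{\chi u,R\chi u}+i\jb{R^*\chi u,\chi\tau m}.
\]
By \eqref{nu} and \eqref{mubd}, both inner products on the right have $L^1_y$-norm
$O(\E(\kk))$. Since $q\to\mu(i\kk)$ as $y\to-\infty$, Gronwall's inequality gives
$|q|\les\E(\kk)$.

Let $g=u+i\kk m$. Both $g$ and $m$ solve $\dt f=iHf$. By \eqref{virial} and \eqref{chim},
\[
-\tfrac12\dt\jb{g,\tau m}=\jb{\chi g,A\chi m}
=\|\chi g\|^2+iq\jb{\chi g,\chi u}+i\jb{\chi g,\chi\tau m}.
\]
Also $|\jb{g,\tau m}|\leq2\pi|q|+\kk\|m\|^2\les\E(\kk)$. Integrating in time, we find
\begin{equation}\label{LS2}
\|\chi g\|_{L^2_{T,x}}^2\les(1+T)\E(\kk)+\E(\kk)^2\|\chi u\|_{L^2_{T,x}}^2 .
\end{equation}
Since $\|\chi u\|\leq\|\chi g\|+\kk\|m\|$, using \eqref{LS2} for one large $\kk$ bounds
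$\|\chi u_n\|_{L^2_{T,x}}$ uniformly in $n$. Letting $\kk\to\infty$ in \eqref{LS2} then gives
\eqref{LS}.
\end{proof}

\section{The flow on the phase space}\label{SEC:flow}

\subsection{The phase space}
For $u\in H^\infty$, let $\TT(u)=(A_u,L_u,m_u(i))$. Convergence of such triples (two
self-adjoint operators and a vector in $L^2$) is induced by a complete metric $d_0$. For each
operator one may use $\sum_j2^{-j}\sup_{|\theta|\leq1}\|(e^{i\theta A}-e^{i\theta A'})e_j\|$,
with $(e_j)$ an orthonormal basis. We define $\X$ as the completion of $H^\infty$ under
\[
d(u,v)=d_0\big(\TT(u),\TT(v)\big)+\sup_{N\geq0}|\Theta_u(i-N)-\Theta_v(i-N)| .
\]
This is a metric because $u=(L_u-i)m_u(i)$.

Given a sequence $u_n\in H^\infty$, we write $A_n$, $m_n$, $\Theta_n$, and so on, for the
associated objects. (The family $A_k$ is not used in this section.) We call the sequence
\emph{tame} if $\TT(u_n)$ converges and $\lim_{\kk\to\infty}\sup_n\E_n(\kk)=0$. In this case
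$m_n(z)$ converges for all non-real $z$. So does $\mu_n(z)$, by \eqref{mubd} and the identity
$2\pi(\mu(z)-\mu(i\kk))=(z-i\kk)\jb{m(\cj z),m(i\kk)}$.

\begin{lemma}\label{LEM:Cauchy}
A sequence $u_n\in H^\infty$ is $d$-Cauchy if and only if $\TT(u_n)$ converges and
\begin{equation}\label{tight}
\lim_{N\to\infty}\sup_n\Theta_n(i-N)=0 .
\end{equation}
Such a sequence is tame.
\end{lemma}

\begin{proof}
Necessity is clear, and tameness follows from \eqref{elem}. Conversely, \eqref{tight} implies
that the measures $\arccot(\ld)\,d\nu_n$ are bounded and tight. For large $\kk$,
$\I_n(i\kk)=\arctan\mu_n(i\kk)$ converges. Since $\I$ determines $\nu$, these measures have only
one weak limit point. Thus the monotone functions $N\mapsto\Theta_n(i-N)$ converge pointwise to
a continuous function that vanishes at infinity, and so they converge uniformly.
\end{proof}

\subsection{Convergence of the propagators}
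Let $u_n$ be tame, with $A_n\to A$. The bound \eqref{Gbd} is uniform in $n$, and the resolvents
of $G_n^\pm$ converge strongly by \eqref{rank1}. Hence, for each Gaussian $\varphi$, the
operators $\varphi(G_n^\pm)$ and their adjoints converge strongly. The limits $\varphi^\pm$
satisfy \eqref{F0}, so they depend only on $A$.

Call a pair of contractions $(U,V)$ \emph{admissible} for $(A,t)$ if \eqref{F1} and \eqref{F2}
hold for both signs and all $\varphi$ and $f$. Let $U_n$, $V_n$ be the propagators of the
solution with datum $u_n$. By Proposition~\ref{PROP:formula}, if $t_n\to t$, every weak limit
point of $(U_n(t_n),V_n(t_n))$ is admissible.

\begin{lemma}\label{LEM:rigid}
Let $A$ be as above. If $(U_1,V_1)$ and $(U_2,V_2)$ are admissible for $(A,t)$, then
$U_1U_2^*=V_1V_2^*$, and this operator is multiplication by a function $\zeta$ with
$|\zeta|\leq1$.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty$. By \eqref{F2}, we may use $e^{\mp2tA}\varphi(A)V_2^*f$ in place of $f$ in
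\eqref{F1}. This gives
\begin{equation}\label{rigid1}
e^{\pm x}V_1\varphi(A)^2V_2^*f=U_1(\varphi^\pm)^2U_2^*e^{\pm x}f .
\end{equation}
Take $\varphi_\eps(z)=e^{-\eps^3z^2\pm i\eps z}$. We claim that $\varphi_\eps^\pm\to1$ strongly
as $\eps\downarrow0$. By symmetry, consider the upper sign.

In \eqref{calc} for $G_n^+$, move the upper line to $\Im z=\frac1{2\eps^2}$. By \eqref{Gbd},
its contribution is at most
\[
Ce^{-\frac1{4\eps}}\int e^{-\eps^3\ld^2+2C\eps^2|\ld|}\,d\ld=o(1),
\]
uniformly in $n$. On the lower line,
$(z-G_n^+)^{-1}=i\int_0^\infty e^{i\theta(G_n^+-z)}d\theta$. Its contribution is therefore
$\int_0^\infty p(\theta)e^{i\theta G_n^+}d\theta$, where $p$ is the normal density with mean
$\eps$ and variance $2\eps^3$. This is a contraction, so $\|\varphi_\eps^+\|\leq1+o(1)$. By
\eqref{F0}, $\varphi_\eps^+\to1$ weakly. Together these prove the claim.

Put $Z=V_1V_2^*$ and $Z'=U_1U_2^*$. Letting $\eps\to0$ in \eqref{rigid1}, we see that their
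Schwartz kernels satisfy $Z'(x,x')=e^{\pm(x-x')}Z(x,x')$ for both signs. Hence
$(x-x')Z(x,x')=0$. It follows that $Z'=Z$ and that $Z$ commutes with multiplication by
$C_c^\infty$ functions. So $Z$ is a multiplication operator.
\end{proof}

\begin{proposition}\label{PROP:flow}
Let $u_n$ be smooth solutions whose initial data are $d$-Cauchy, and let $t_n\to t$. Then
$U_n(t_n)$ and $V_n(t_n)$ converge strongly to unitary operators, and $u_n(t_n)$ is $d$-Cauchy.
Moreover, $m_{u_n(\cdot)}(z)$ converges in $C(\R;L^2)$ for each non-real $z$, and $u_n$
converges in $L^2_{\loc}(\R^2)$.
\end{proposition}

\begin{proof}
Write $U_n=U_n(t_n)$ and $V_n=V_n(t_n)$, and let $A_n$, $G_n^\pm$ refer to time $0$. Let
$(U,V)$ and $(U',V')$ be weak limit points of $(U_n,V_n)$, possibly equal. By
Lemma~\ref{LEM:rigid}, $U'U^*=V'V^*=\zeta$. For Schwartz $f$, put $f_N=e^{-iNx}f$. By
Lemma~\ref{LEM:wave} with $z=i-N$ and by \eqref{tight}, both $V^*f_N$ and $V'^*f_N$ equal
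$S(-t)f_N+o(1)$ as $N\to\infty$. Therefore
\[
\jb{f,\zeta f}=\jb{f_N,\zeta f_N}=\jb{V'^*f_N,V^*f_N}\to\|f\|^2,
\]
and $\zeta=1$. Since all four operators are contractions, $U^*=U'^*$ and $V^*=V'^*$, and these
are isometries. Hence $U_n^*\to U^*$ and $V_n^*\to V^*$ strongly.

Let $f\in C_c^\infty$ and let $\varphi$ be a Gaussian. The sequence $V_n\varphi(A_n)f$ is
bounded in $H^{1/8}$, by Lemma~\ref{LEM:H18} at time $t_n$ and Lemma~\ref{LEM:Lax}. It is
bounded in $L^2(e^{2|x|}dx)$, by \eqref{F1} for the Gaussians $e^{\mp2t_nz}\varphi(z)$. So it is
precompact in $L^2$. The vectors $\varphi(A)f$ are dense, hence $V_n\to V$ strongly. Now
\eqref{F1} shows that $U_n\varphi^\pm e^{\pm x}f$ converges in $L^2(\{\pm x<0\})$. The vectors
$\varphi^\pm e^{\pm x}f$ are dense, since $\varphi_\eps^\pm\to1$. Using both signs, we get
$U_n\to U$ strongly. In particular, $U$ and $V$ are unitary.

By Lemma~\ref{LEM:Lax}, $\TT(u_n(t_n))$ converges, and $\Theta_n$ is conserved. So $u_n(t_n)$
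is $d$-Cauchy. Since the convergent sequence $t_n$ was arbitrary, the strong convergence of
$U_n(t)$ is locally uniform in $t$. Thus $m_{u_n(t)}(z)=U_n(t)m_{u_n(0)}(z)$ converges in
$C(\R;L^2)$. The last claim follows from \eqref{LS}.
\end{proof}

\section{Global well-posedness}

It remains to show that convergence in $H^{r,s}$ implies the Cauchy property for $d$.

\subsection{Rough initial data}
Let $B=uF^{1/2}$ and $T(z)=B^*R_D(z)B$. For $u\in H^\infty$,
\begin{equation}\label{BS}
(A_u-z)^{-1}=R_D(z)-R_D(z)B\big(1+T(z)\big)^{-1}B^*R_D(z).
\end{equation}

\begin{lemma}\label{LEM:Theta}
Let $u\in H^\infty$ and $z=\ld+i\kk$ with $\kk\geq1$. If $\Re T(z)\geq-\frac12$, then
\[
\Theta(z)\les\int\frac{\kk}{\kk+(\xi-\ld)_+}|\ft u(\xi)|^2d\xi .
\]
\end{lemma}

\begin{proof}
We derive a form of the Birman--Solomyak formula \cite{BS}. Let $K=uF(D-k)\cj u$ and
$R=(D+\theta K-z)^{-1}$. Since $K$ is bounded, $Ru\in\hs$ and $\partial_kK=-\Gamma_k\in\tc$, we
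may differentiate and cycle the trace to get
\[
\partial_k\tr(RKR^*)=-\partial_\theta\big[\theta\tr(\Gamma_kRR^*)\big].
\]
Integrate over $0\leq\theta\leq1$ and $k\geq0$. As $\tr(RKR^*)\to0$ when $k\to\infty$, this gives
\[
\Theta(z)=\kk\int_0^1\big\|R_D(z)B\big(1+\theta T(z)\big)^{-1}\big\|_{\hs}^2d\theta
\leq\frac{2}{\pi}\iint\frac{\kk F(\eta)|\ft u(\xi)|^2}{|\xi+\eta-z|^2}\,d\eta\,d\xi .
\]
The claim follows by integrating in $\eta$.
\end{proof}

\begin{proposition}\label{PROP:L2}
The inclusion $H^\infty\subset\X$ extends to a continuous injection $L^2\to\X$.
\end{proposition}

\begin{proof}
For $\pm\Im z>0$, the kernel of $R_D(z)$ is $\pm ie^{iz(x-x')}\ind_{\pm(x-x')>0}$. Hence
$R_D(z)$ maps $L^1+L^2$ to $L^2\cap L^\infty$, and for $u,v\in L^2$,
\begin{equation}\label{L2bd}
\|\cj uR_D(z)v\|_{\hs}\leq\|u\|\|v\|,\qquad
\lim_{\kk\to\infty}\|\cj uR_D(\pm i\kk)\|_{L^1\to L^2}=0 .
\end{equation}
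Let $u_n\in H^\infty$ converge to $u$ in $L^2$. For $z=\pm i\kk$ with $\kk$ large, we have
$\|T_n(z)\|\leq\frac12$, and \eqref{BS} converges in norm. The limit sends $g$ to the unique
solution $f\in L^2\cap L^\infty$ of
\begin{equation}\label{ODE}
(D-z)f+uF(\cj uf)=g ,
\end{equation}
so it is injective. Thus $A_{u_n}$ converges. Since $J_{u_n}\to J_u$ in $\hs$, the triples
$\TT(u_n)$ converge. We denote the limit by $\TT(u)=(A_u,L_u,(L_u-i)^{-1}u)$; it determines $u$.

The operator $T_n(i-N)$ is unitarily equivalent to
$F^{1/2}(D-N)\,\cj{u_n}R_D(i)u_n\,F^{1/2}(D-N)$. By \eqref{L2bd}, it tends to zero in $\hs$ as
$N\to\infty$, uniformly in $n$. Lemma~\ref{LEM:Theta} now gives \eqref{tight}, and
Lemma~\ref{LEM:Cauchy} applies.
\end{proof}

\begin{proposition}\label{PROP:rough}
For $r>0$, the inclusion $H^\infty\subset\X$ extends to a continuous injection
$H^{r,-1/2}\to\X$.
\end{proposition}

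\begin{proof}
Let $u_n\in H^\infty$ converge to $u$ in $H^{r,-1/2}$. Multiplying the data by $e^{i\ell x}$
conjugates $A$ and $L$ by $e^{i\ell x}$ and shifts them, and $\nu$, by $\ell$. This does not
affect the criterion in Lemma~\ref{LEM:Cauchy}, or the equality of two limiting triples. The
weight defining $H^{r,-1/2}$ is decreasing and vanishes at $+\infty$. So
$\|e^{i\ell x}u_n\|_{H^{r,-1/2}}$ decreases to zero as $\ell\to+\infty$, uniformly in $n$. We may
therefore assume that $\|u_n\|_{H^{r,-1/2}}\leq\delta$, with $\delta=\delta(r)$ small.

\smallskip\noindent\textbf{Step 1: Coercivity.}
Writing $f_\pm=\PP_\pm f$, we split
\[
Bw=u_+w_++B^\flat w,\qquad B^\flat w=u_-F^{1/2}w+u_+(F^{1/2}-\PP_+)w .
\]
The symbol of $F^{1/2}-\PP_+$ decays exponentially. Moreover, $H^r\cdot L^2\subset H^{-1/2}$
because $r>0$, and $H^{-1/2}\cdot H^1\subset H^{-1/2}$. Hence
\begin{equation}\label{Bbd}
\|B^\flat\|_{L^2\to H^{-1/2}}+\|B\|_{H^1\to H^{-1/2}}+\|B\|_{L^2\to H^{-1}}
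\les\|u\|_{H^{r,-1/2}} ,
\end{equation}
where the last bound is the Hilbert--Schmidt computation in Lemma~\ref{LEM:Theta}. As
$\PP_-B=\PP_-B^\flat$, we get $\Re T_n(\pm i\kk)\geq-C\delta^2\geq-\frac12$ for $\kk\geq1$.
Applying this to $e^{-i\ld x}u_n$ gives
\begin{equation}\label{ReT}
\Re T_n(\ld+i\kk)\geq-\tfrac12\qquad\text{for }\ld\leq0,\ \kk\geq1 .
\end{equation}
Lemma~\ref{LEM:Theta} now yields \eqref{tight}.

Fix $z=\pm i$. On $\mathcal D=\{w\in L^2:Bw\in H^{-1/2}\}$, define
$\mathfrak a(w',w)=\jb{w',w}+\jb{Bw',R_D(z)Bw}$, and define $\mathfrak a_n$ likewise.
Considering $\Re\mathfrak a+|\Im\mathfrak a|$ and using \eqref{Bbd}, we find
\begin{equation}\label{coer}
|\mathfrak a(w,w)|\sim\|w\|^2+\|Bw\|_{H^{-1/2}}^2=:\|w\|_{\mathcal D}^2 .
\end{equation}
The same holds for $\mathfrak a_n$ and $B_n$, uniformly in $n$.

\smallskip\noindent\textbf{Step 2: $H^1$ is dense in $\mathcal D$.}
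By \eqref{Bbd}, it suffices to approximate $w=w_+\in\mathcal D$ in the norm
$\|w\|+\|u_+w\|_{H^{-1/2}}$. Identify functions of positive frequency with their holomorphic
extensions to the upper half-plane. Then
\[
\|u_+w\|_{H^{-1/2}}^2\sim\int_0^1\int_\R|u_+(x+iy)\,w(x+iy)|^2\,dx\,dy .
\]
Let $O_j$ be the outer function with boundary modulus $\min(1,j/|w|)$ and $O_j(i)>0$. Then
$|O_j|\leq1$ and $O_j\to1$ in the half-plane. So $O_jw\to w$ in $L^2$, and by dominated
convergence also in $\mathcal D$. We may thus assume that $w$ is bounded. In that case
$w(\cdot+i\eps)\in H^1$ converges to $w$ in $\mathcal D$, again by dominated convergence.

\smallskip\noindent\textbf{Step 3: Convergence of the triples.}
Let $g\in H^{-1/2}$. By \eqref{BS}, $(A_{u_n}-z)^{-1}g=R_D(z)(g-B_nw_n)$, where
\begin{equation}\label{var}
\mathfrak a_n(w',w_n)=\jb{B_nw',R_D(z)g}\qquad\text{for all }w'\in L^2 .
\end{equation}
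By \eqref{coer}, $\|w_n\|+\|B_nw_n\|_{H^{-1/2}}\les\|g\|_{H^{-1/2}}$. By \eqref{Bbd}, each weak
limit point of $(w_n,B_nw_n)$ has the form $(w,Bw)$ with $w\in\mathcal D$, and
\begin{equation}\label{var2}
\mathfrak a(w',w)=\jb{Bw',R_D(z)g}
\end{equation}
for $w'\in H^1$. By Step 2 this holds for all $w'\in\mathcal D$, so $w$ is unique by
\eqref{coer}. For $w'\in H^1$, \eqref{var} and \eqref{var2} give
$\mathfrak a_n(w_n-w',w_n-w')\to\mathfrak a(w-w',w-w')$. Taking $w'$ close to $w$ in
$\mathcal D$ and using \eqref{coer}, we conclude that $B_nw_n\to Bw$ strongly in $H^{-1/2}$.

Thus the operators $(A_{u_n}-z)^{-1}:H^{-1/2}\to H^{1/2}$ are bounded by an absolute constant
and converge strongly. The limit is injective: if $g=Bw$, then \eqref{var2} forces $w=0$.

By \eqref{J}, $J_uf$ is the product of $u$ and a function whose $W^{1,\infty}$-norm is
$O(\|u\|_{H^{-1/2}}\|f\|_{H^{1/2}})$. So the operators $J_{u_n}:H^{1/2}\to H^{-1/2}$ have norm
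$O(\delta^2)$ and converge in norm. By a Neumann series, $(L_{u_n}-z)^{-1}$ also converges
strongly to an injective operator $\mathcal R(z):H^{-1/2}\to H^{1/2}$. Hence $A_{u_n}$ and
$L_{u_n}$ converge, and $m_n(i)\to\mathcal R(i)u$. By Lemma~\ref{LEM:Cauchy}, $u_n$ is
$d$-Cauchy. The limiting triple determines $\mathcal R(i)$ and $\mathcal R(i)u$, and hence $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:GWP}}
Under \eqref{range}, the space $H^{r,s}$ embeds in $L^2$, or in $H^{r,-1/2}$ with $r>0$. The
first assertion and (i) therefore follow from Propositions~\ref{PROP:flow}, \ref{PROP:L2} and
\ref{PROP:rough}. Part (ii) follows from $u_n(t)=U_n(t)u_{0,n}$ and
Proposition~\ref{PROP:flow}.

For (iii), let $u_{0,n}\in H^\infty$ converge in $H^{r,s}$. By the Galilean symmetry
$u\mapsto e^{i\ell x+i\ell^2t}u(t,x+2\ell t)$, we may assume \eqref{ReT}. Then
Lemma~\ref{LEM:Theta} and \eqref{elem} give \eqref{decay} with $r_*=\min(r,\frac12+s)$,
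uniformly in $n$ and $t$. Increasing $\sigma$ if necessary, we may assume that $\sigma$ and
$\rho$ are as in Lemma~\ref{LEM:Sob}. So $u_n$ is bounded in $L^\infty(\R;H^{\rho',\sigma})$ for
some $\rho'>\rho$. By interpolation, it suffices to prove convergence in $C(\R;H^\sigma)$.

Fix $n$ and $t$, and let $g=u+i\kk m(i\kk)$ and $R=(A-i\kk)^{-1}$, with $\kk$ large. By
\eqref{chim},
\[
\chi_yg=AR\chi_yu-\kk q_yR\chi_yu-\kk R\chi_y\tau_ym .
\]
By Plancherel's theorem, $\|g\|_{H^\sigma}^2\sim\int\|\chi_yg\|_{H^\sigma}^2dy$. Hence
\eqref{Sob}, \eqref{nu} and \eqref{mubd} give
\[
\|g\|_{H^\sigma}^2\les\int\jb\ld^{2s'}\Big(\frac{\ld^2}{\ld^2+\kk^2}+\E(\kk)^2\Big)d\nu
+\frac{\E(\kk)}\kk .
\]
Since $\nu([-N,N])\les N^{-2s}$ and $s'<s$, the right side tends to zero as $\kk\to\infty$,
uniformly in $n$ and $t$. For each $\kk$, $m_{u_n(\cdot)}(i\kk)$ converges in $C(\R;L^2)$. This
completes the proof.\qed

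\section{Ill-posedness}

\subsection{Concentration and phase jumps}
Write $\psi_K=K^{1/2}\psi(K\,\cdot)$ and $M_\theta=\exp(i\theta\ind_{x>0})$. For $v\in L^2$, let
\[
\TT^\theta(v)=\big(M_\theta^*A_{M_\theta v}M_\theta,\ M_\theta^*L_{M_\theta v}M_\theta,\
M_\theta^*m_{M_\theta v}(i)\big).
\]

\begin{lemma}\label{LEM:jump}
There is a continuous function $\vartheta$ on $\{\psi\in L^2:\|\psi\|\leq\frac12\}$, with values
in $[0,1]$ and $\vartheta(\psi)\sim\|\PP_-\psi\|^2$, such that
$\TT(v+\psi_K)\to\TT^{\vartheta(\psi)}(v)$ as $K\to\infty$, for every $v\in L^2$.
\end{lemma}

\begin{proof}
By the contraction principle, there is a unique bounded solution of
\[
j(x)=1-i\int_{-\infty}^x\psi\,w\,dx',\qquad w=\PP_+(\cj\psi j),
\]
and it depends continuously on $\psi$. We have $|j(\infty)|^2-1=2\Re(-i\|w\|^2)=0$. Moreover,
$j(\infty)-1=-i\jb{\PP_+\cj\psi,w}$ and $\|w-\PP_+\cj\psi\|\leq\frac13\|\PP_+\cj\psi\|$. So
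$j(\infty)=e^{-i\vartheta}$, where $\vartheta=\vartheta(\psi)$ has the stated size.

Let $u_K=v+\psi_K$. By \eqref{L2bd}, we can fix $z=i\kk$ such that $\|T(z)\|\leq\frac12$ for
$M_\vartheta v$ and for all $u_K$. By \eqref{BS}, $(A_{u_K}-z)^{-1}$ is then uniformly bounded
from $L^1+L^2$ to $L^2\cap L^\infty$. Let $g\in L^2$ and $f^K=(A_{u_K}-z)^{-1}g$. By
\eqref{ODE}, the variation of $f^K$ on an interval $I$ is $O(|I|^{1/2}+\|u_K\|_{L^2(I)})$. So,
along a subsequence, $f^K\to f$ locally uniformly on $\R\setminus\{0\}$,
$f^K(\cdot/K)\to\wt\jmath$ locally uniformly on $\R$, and $\wt\jmath(\pm\infty)=f(0\pm)$. Since
$F(K\xi)\to\ind_{\xi>0}$,
\[
u_KF(\cj{u_K}f^K)=vF(\cj vf)+K\big[\psi\,\PP_+(\cj\psi\,\wt\jmath)\big](K\,\cdot)+o(1)
\qquad\text{in }L^1 .
\]
Inserting this in \eqref{ODE} shows that $f^K\to f$ in $L^2$, that $\wt\jmath=f(0-)j$, and that
$(D-z)f+vF(\cj vf)=g$ away from the origin. Thus $M_\vartheta f$ is continuous and solves
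\eqref{ODE} with $(u,g)$ replaced by $(M_\vartheta v,M_\vartheta g)$. By uniqueness,
$A_{u_K}\to A_*:=M_\vartheta^*A_{M_\vartheta v}M_\vartheta$.

The second entry of $\TT^\vartheta(v)$ is $L_*=A_*+J_v$. Now let $f=(L_*-z)^{-1}g$ and
$f^K=(A_{u_K}-z)^{-1}(g-J_vf)$, so that $f^K\to f$ in $L^2$. Since $\psi_K\to0$ in $L^1+L^2$,
\eqref{J} shows that $(L_{u_K}-z)f^K-g=J_{u_K}f^K-J_vf\to0$ in $L^1+L^2$. By the resolvent
identity, $(L_{u_K}-z)^{-1}$ is uniformly bounded from $L^1+L^2$ to $L^2$. Hence
$L_{u_K}\to L_*$ and $(L_{u_K}-z)^{-1}u_K\to(L_*-z)^{-1}v$.
\end{proof}

\begin{lemma}\label{LEM:amplify}
Suppose that $r<0$, or that $r=0$ and $s<0$. Let $0<\eps\leq\frac12$. The following holds with
$\theta=\pi$.

\smallskip\noindent
$(P_\theta)$ There is $C>0$ such that, for every $v\in L^2$, there are $w_n\in H^\infty$ with
\[
\|w_n\|\leq C,\qquad\limsup_n\|w_n\|_{H^{r,s}}\leq\eps,\qquad\TT(v+w_n)\to\TT^\theta(v).
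\]
\end{lemma}

\begin{proof}
Take a Schwartz function $\psi$ of negative frequency with $\|\psi\|=\eps$. Since $r\leq0$,
Lemma~\ref{LEM:jump} gives $(P_{\theta_0})$ with $\theta_0=\vartheta(\psi)\in(0,1]$.

Fix a Schwartz function $\phi$ with $\phi(0)\neq0$ and $\|\phi\|\leq\frac12$. We take $\ft\phi$
supported in $[1,2]$ if $s<0$, and in $[-2,-1]$ otherwise. In both cases
$\|\phi_K\|_{H^{r,s}}\to0$. For $0\leq c\leq1$, Lemma~\ref{LEM:jump} gives
\[
\TT^\theta(v+c\phi_K)\to\TT^{\theta'}(v),\qquad\theta'=\theta+\vartheta(cM_\theta\phi).
\]
Applying $(P_\theta)$ to each $v+c\phi_K$ and passing to a diagonal sequence, we see that
$(P_\theta)$ implies $(P_{\theta'})$.

For $\theta\in[\theta_0,\pi]$, the function $M_\theta\phi$ has a jump at the origin, so its
Fourier transform has size $|\xi|^{-1}$ as $\xi\to-\infty$. Hence $\vartheta(M_\theta\phi)$ is
positive, and by continuity it is bounded below on $[\theta_0,\pi]$. We reach $\pi$ in finitely
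many steps, taking $c=1$ except in the last.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:ill}}
We distinguish two cases.

\smallskip\noindent
\underline{$\bullet$ \textbf{Case 1:} $r<0$, or $r=0$ and $s<0$.}

\smallskip\noindent
Let $f\in C_c^\infty(\R\setminus\{0\})$ be even and nonzero. Then $M_\pi f$ is odd, so
$S(t)M_\pi f$ vanishes at $x=0$. On the other hand,
$(S(t)f)(0)=ct^{-1/2}\int e^{-ix^2/4t}f\,dx$ is analytic in $t>0$ and not identically zero. So
there is $\Psi\in C_c^\infty((0,T)\times\R)$ with
$|\iint\Psi\,S(t)f|>\iint|\Psi||S(t)M_\pi f|$. Let $u$ and $v$ be the smooth solutions with
data $u_0=\delta f$ and $v_0=\delta M_\pi f$. By \eqref{H1} and Duhamel's formula, they differ
from the linear solutions by $O(\delta^3)$ in $C([0,T];L^2)$. Fix $\delta$ so small that
\begin{equation}\label{gap}
\Big|\iint\Psi u\Big|>\iint|\Psi||v| .
\end{equation}

Given $\eps$, let $u_n$ be the solutions with data $u_0+w_n$, where $w_n$ comes from
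Lemma~\ref{LEM:amplify} applied to $u_0$. These data are bounded in $L^2$, hence tame by
\eqref{elem}. Let $U_v$, $V_v$ be the propagators of $v$. Since $M_\pi$ commutes with
$e^{\pm x}$, the pair $(U_v(t)M_\pi,V_v(t)M_\pi)$ is admissible for $(M_\pi A_{v_0}M_\pi,t)$. By
Lemma~\ref{LEM:rigid}, every weak limit point of $U_n(t)$ has the form $\zeta U_v(t)M_\pi$ with
$|\zeta|\leq1$. So every weak limit point of $m_{u_n(t)}(i\kk)$ is bounded pointwise by
$|m_{v(t)}(i\kk)|$. Fatou's lemma in $t$ gives
\[
\limsup_n\Big|\iint\Psi\,\kk\,m_{u_n}(i\kk)\Big|\leq\iint|\Psi|\,|\kk\,m_v(i\kk)| .
\]
Letting $\kk\to\infty$ and using \eqref{LS}, we obtain
$\limsup_n|\iint\Psi u_n|\leq\iint|\Psi||v|$. The gap in \eqref{gap} does not depend on $\eps$.
A diagonal sequence with $\eps\to0$ therefore converges to $u_0$ in $H^{r,s}$, while the
solutions do not converge to $u$ as distributions.

\smallskip\noindent
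\underline{$\bullet$ \textbf{Case 2:} $s<-\frac12$.}

\smallskip\noindent
Let $u_{0,n}=\sqrt n\,e^{inx}\phi$ with $0\neq\ft\phi\in C_c^\infty$. Then $u_{0,n}\to0$ in
$H^{r,s}$. By conservation, $\|u_n\|\les n^{1/2}$ and $\|L_{u_n}u_n\|\les n^{3/2}$ at all times.
Fix a nonzero $\Psi\in C_c^\infty(\R)$ with $\Psi\geq0$. The continuity equation
$\dt|u|^2=2\dx\Re(\cj uL_uu)$ gives $|\dt\int\Psi|u_n|^2dx|\les n^2$. So
$\int\Psi|u_n|^2dx\gtrsim n$ for $|t|\leq c/n$, and $u_n$ does not tend to zero in
$L^2_{\loc}((-T,T)\times\R)$.\qed

\begin{thebibliography}{99}

\bibitem{PdM}
J.~Angulo Pava, R.~P. de Moura,
{\it Ill-posedness and the nonexistence of standing-waves solutions for the nonlocal nonlinear
Schr\"odinger equation}, Differential Integral Equations 20 (2007), 1107--1130.

\bibitem{BK}
M.~Sh. Birman, M.~G. Krein,
{\it On the theory of wave operators and scattering operators},
Dokl. Akad. Nauk SSSR 144 (1962), 475--478.

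\bibitem{BS}
M.~Sh. Birman, M.~Z. Solomyak,
{\it Remarks on the spectral shift function}, J. Soviet Math. 3 (1975), 408--419.

\bibitem{CFL1}
A.~Chapouto, J.~Forlano, T.~Laurens,
{\it On the well-posedness of the intermediate nonlinear Schr\"odinger equation on the line},
arXiv:2511.00302 (2025).

\bibitem{CFL}
A.~Chapouto, J.~Forlano, T.~Laurens,
{\it Sub-critical well-posedness for the intermediate nonlinear Schr\"odinger equation on the
line}, arXiv:2608.06298 (2026).

\bibitem{dM}
R.~P. de Moura,
{\it Well-posedness for the nonlocal nonlinear Schr\"odinger equation},
J. Math. Anal. Appl. 326 (2007), 1254--1267.

\bibitem{dMP}
R.~P. de Moura, D.~Pilod,
{\it Local well-posedness for the nonlocal nonlinear Schr\"odinger equation below the energy
space}, Adv. Differential Equations 15 (2010), 925--952.

\bibitem{FR}
R.~L. Frank, L.~Read,
{\it Jost solutions and direct scattering for the continuum Calogero--Moser equation},
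arXiv:2510.11403 (2025).

\bibitem{Ger}
P.~G\'erard,
{\it An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. 5 (2023), 593--603.

\bibitem{GL}
P.~G\'erard, E.~Lenzmann,
{\it The Calogero--Moser derivative nonlinear Schr\"odinger equation},
Comm. Pure Appl. Math. 77 (2024), 4008--4062.

\bibitem{Had}
S.~Hadama,
{\it Small-data $L^2$ theory for the intermediate NLS and the Calogero--Moser derivative NLS},
arXiv:2608.01138 (2026).

\bibitem{KT}
T.~Kappeler, P.~Topalov,
{\it Global wellposedness of KdV in $H^{-1}(\mathbb T,\R)$}, Duke Math. J. 135 (2006), 327--360.

\bibitem{Kato}
T.~Kato, {\it Perturbation theory for linear operators}, 2nd ed., Springer, Berlin, 1976.

\bibitem{KLV}
R.~Killip, T.~Laurens, M.~Vi\c{s}an,
{\it Scaling-critical well-posedness for continuum Calogero--Moser models on the line},
Commun. Am. Math. Soc. 5 (2025), 284--320.

\bibitem{KV}
R.~Killip, M.~Vi\c{s}an,
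{\it KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019), 249--305.

\bibitem{OP}
M.~A. Olshanetsky, A.~M. Perelomov,
{\it Classical integrable finite-dimensional systems related to Lie algebras},
Phys. Rep. 71 (1981), 313--400.

\bibitem{Pel1}
D.~E. Pelinovsky,
{\it Intermediate nonlinear Schr\"odinger equation for internal waves in a fluid of finite
depth}, Phys. Lett. A 197 (1995), 401--406.

\bibitem{Pel3}
D.~E. Pelinovsky, R.~H.~J. Grimshaw,
{\it A spectral transform for the intermediate nonlinear Schr\"odinger equation},
J. Math. Phys. 36 (1995), 4203--4219.

\bibitem{RS}
M.~Reed, B.~Simon,
{\it Methods of modern mathematical physics}, vols. I and II, Academic Press, New York, 1972
and 1975.

\bibitem{Tut}
Y.~Tutiya,
{\it Bright $N$-solitons for the intermediate nonlinear Schr\"odinger equation},
J. Nonlinear Math. Phys. 16 (2009), 7--23.

\bibitem{Yaf}
D.~R. Yafaev,
{\it Mathematical scattering theory: general theory}, Amer. Math. Soc., Providence, RI, 1992.

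\end{thebibliography}
\end{document}
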